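\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{label=\rm{(\arabic*)},leftmargin=*}
\usepackage[colorlinks,linktocpage]{hyperref}

\newtheorem{mytheorem}{Theorem}
\renewcommand{\themytheorem}{\Alph{mytheorem}}
\newtheorem{mycorollary}[mytheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{notation}[lemma]{Notation}

\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\A{{\mathbb A}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Gm{{\mathbb G}_{\mathrm m}}
\newcommand\GL{\mathrm{GL}}
\newcommand\SL{\mathrm{SL}}
\newcommand\Spec{\mathrm{Spec}}
\newcommand\OO{\mathcal O}
\newcommand\GG{\mathcal G}
\newcommand\cl[1]{\langle #1\rangle}
\DeclareMathOperator\sgn{sgn}
\DeclareMathOperator\Int{int}

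\title{Real loci of real forms of affine spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to a Euclidean factor, the manifolds with finite fundamental group that are real loci of real forms of complex affine spaces. They are the interiors of the compact stably parallelisable manifolds that have the mod~$2$ homology of a point. In particular, the converse of Smith's fixed point theorem holds for polynomial real structures on $\C^n$ and finite complexes of any dimension with finite fundamental group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{real form} of $\A^n_\C$ is a real algebraic variety $X$ with $X_\C\simeq\A^n_\C$. Its real locus $X(\R)$ is thus the fixed point set of an involution of $\C^n$ whose components are polynomials in $\overline{z}_1,\ldots,\overline{z}_n$. For $n\le 2$, Kambayashi \cite{Kam} showed that $X\simeq\A^n_\R$. The same holds for $n=3$ in the presence of suitable group actions \cite{DGL}, and, by a result of Blanc, Bot and Poloni \cite{BBP}, when the real structure is compatible with a coordinate projection. The existence of a nontrivial real form for some $n\ge3$ is recorded as an open problem in \cite{BBP}.

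In this article, we ask which manifolds can be the real locus of a real form of an affine space.

There is one classical restriction. By Smith theory, $X(\R)$ is \emph{mod $2$ acyclic}, that is, it has the homology of a point with coefficients in $\Z/2$. In topology this is the only restriction: Jones \cite{Jones} proved that every finite mod~$2$ acyclic complex is the fixed point set of an involution of a finite contractible complex. His construction attaches free cells, and gives no algebraic variety, let alone an affine space. In real algebraic geometry, attention has mostly gone to the opposite situation, where the real locus is Euclidean and the complexification is exotic; see \cite{DM}.

We prove that Jones' theorem holds for polynomial real structures, under a hypothesis on the fundamental group alone.

\begin{mytheorem}\label{ThmA}
Let $K$ be a finite connected CW complex whose fundamental group is finite, or is generated by elements of odd order. Then $K$ is homotopy equivalent to the real locus of a real form of some affine space if and only if $K$ is mod~$2$ acyclic.
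\end{mytheorem}

So nontrivial real forms of affine spaces exist (contrary to the statement of the preprint \cite{Sub}), and their real loci carry all the odd-primary homotopy theory of finite complexes with finite homology: no further condition is imposed on homology groups, cup products, Steenrod operations or Postnikov invariants. For diffeomorphism types there is exactly one more obstruction, once Euclidean factors are allowed.

\begin{mytheorem}\label{ThmB}
Let $W$ be a compact connected smooth manifold with boundary whose fundamental group is finite, or is generated by elements of odd order. The following conditions are equivalent:
\begin{enumerate}
\item For some $k\ge0$, the manifold $\Int(W)\times\R^k$ is diffeomorphic to the real locus of a real form of an affine space.
\item The manifold $W$ is mod~$2$ acyclic and stably parallelisable.
\end{enumerate}
\end{mytheorem}

\begin{mycorollary}\label{CorC}
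A finite group $G$ is the fundamental group of the real locus of a real form of an affine space if and only if its abelianisation and its Schur multiplier both have odd order.
\end{mycorollary}

For instance, all groups of odd order and the group $\SL_2(\mathbb F_5)$ occur, but the alternating group $\mathfrak A_5$ does not. Our forms have large dimension, and we say nothing about $\A^3_\C$. We also leave open whether the hypothesis on the fundamental group can be removed from Theorems~\ref{ThmA} and~\ref{ThmB}.

The proof of Theorem~\ref{ThmA} is an induction. Attaching cones over Moore spaces to $K$ gives a simpler complex, which we may assume to be realised by a form $N$. We then remove the cones again, by constructing a morphism $X\to N$ that is a trivial affine space bundle over $\C$, and whose real fibres are Moore spaces above the cones and are contractible elsewhere (Section~\ref{Sec:Real}). The fibres come from Section~\ref{Sec:Moore}, where we construct a family of forms whose real loci depend on the signs of the parameters. Section~\ref{Sec:Ext} provides the tools to extend such a family across the divisors where it degenerates.

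Several ideas are borrowed. We use affine modifications \cite{KZ} as algebraic handle attachments, a point of view explained in \cite{ADWW}, together with Asanuma's stable rectification argument \cite{Asa}. Our self-maps of quadrics, whose real and complex degrees differ, are modelled on Morel's Grothendieck--Witt degree \cite{Morel}, although no motivic homotopy theory is used. The commutator argument in Lemma~\ref{Lem:Words} adapts Bak's localisation method \cite{Bak}. The use of square roots to control functions at infinity goes back to Mostowski (see \cite[\S2.7]{BCR}), and Lemma~\ref{Lem:Thick} is an argument of Mazur \cite{Mazur}.

\section{Notation, definitions and reminders}

\subsection{Forms over a base}
All schemes are affine and defined over $\R$, unless otherwise stated. A subscript $\C$ denotes the complexification.

\begin{definition}
Let $B=\Spec(A)$. A \emph{form over $B$}, or over $A$, is an affine $B$-scheme $X$ such that $X_\C\simeq\A^n\times B_\C$ over $B_\C$ for some $n$. It is \emph{trivial} if $X\simeq \A^n\times B$ over $B$, and \emph{framed} if $\Omega_{X/B}$ is free. A topological space is \emph{realisable} if it is homotopy equivalent to the real locus of a form over~$\R$.
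\end{definition}

A form is smooth over its base. Pullbacks and products of forms are forms, and a form over a form over $B$ is a form over $B$. The same holds for framed forms. If $\widetilde B\to B$ is finite and free, then the Weil restriction to $B$ of a form over $\widetilde B$ is a form over $B$, since Weil restriction commutes with complexification and sends affine spaces to affine spaces.

\subsection{Topological reminders}
For $m\ge2$ and $d\ge1$, we denote by $P^m(d)$ the \emph{Moore space} obtained by attaching an $m$-cell to $S^{m-1}$ by a map of degree $d$. It is contractible if $d=1$.

A submersion of manifolds whose fibres are all nonempty and contractible is a homotopy equivalence \cite[Appendix]{Segal}. We shall also use the following standard fact, obtained by covering $L$ with $L_-$, $L_+$ and a tubular neighbourhood of $L_0$.

\begin{lemma}\label{Lem:Cut}
Let $L$ be a manifold and $\tau\colon L\to\R$ be a smooth function having $0$ as a regular value. Denote by $L_-,L_0,L_+$ the subsets where $\tau<0$, $\tau=0$, $\tau>0$.
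\begin{enumerate}
\item The manifold $L$ is homotopy equivalent to the double mapping cylinder of the maps $L_-\leftarrow L_0\to L_+$ that push $L_0$ off itself.
\item Let $(L',\tau')$ be a second such pair and $f\colon L\to L'$ be a smooth map with $\tau'\circ f=\theta\tau$, where $\theta>0$. If $f$ is a homotopy equivalence on each of the three pieces, then $f$ is a homotopy equivalence.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{Lem:Necessary}
If $X$ is a form over $\R$, then $X(\R)$ is mod~$2$ acyclic and stably parallelisable.
\end{lemma}

\begin{proof}
The first assertion is Smith's theorem \cite[Chapter III]{Bredon}. Being semialgebraic, $X(\R)$ has the homotopy type of a finite complex, so its reduced integral homology is finite of odd order. By the Atiyah--Hirzebruch spectral sequence, so is $\widetilde{KO}(X(\R))$. If $T$ is the tangent bundle of $X(\R)$, then $T\oplus T$ is the restriction of the tangent bundle of $X(\C)\simeq\C^n$, hence is trivial. The reduced class of $T$ is therefore zero.
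\end{proof}

\section{Extension of forms across a divisor}\label{Sec:Ext}

If $s$ is a nonzerodivisor of a noetherian ring $A$, we denote by $\widehat A$ the $s$-adic completion of $A$ and write $\widehat A_s=\widehat A[1/s]$. The subring $\widehat A$ is open in $\widehat A_s$, the image of $A_s$ is dense in $\widehat A_s$, and
\begin{equation}\label{Eq:Glue}\tag{$\clubsuit$}
A=A_s\times_{\widehat A_s}\widehat A.
\end{equation}
We first show that a form extends across a divisor as soon as it has a formal section near this divisor. The extension is obtained by rescaling the fibres around the section.

\begin{lemma}\label{Lem:Ext}
Let $A$ be a finitely generated $\R$-algebra, $s\in A$ be a nonzerodivisor, $X$ be a framed form over $A_s$ and $x\in X(\widehat A_s)$. Then $X$ extends to a framed form $X'$ over $A$ which is trivial over $A/(s)$ and satisfies $x\in X'(\widehat A)$. Moreover, for every noetherian $A$-algebra $C$ in which $s$ is a nonzerodivisor, the following hold:
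\begin{enumerate}
\item\label{Ext1} A point of $X(C_s)$ whose image in $X(\widehat C_s)$ lies in $X'(\widehat C)$ belongs to $X'(C)$.
\item\label{Ext2} If $X$ becomes trivial over $C_s$, then $X'(C)\neq\varnothing$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\OO(X)_\C=A_{s,\C}[\eta]$, where $\eta=(\eta_1,\ldots,\eta_n)$, and identify points with their $\eta$-coordinates. Let $\omega=(\omega_1,\ldots,\omega_n)$ be a basis of $\Omega_{X/A_s}$. We have $\omega=G(\eta)\,d\eta$ with $G\in\GL_n(\OO(X)_\C)$. The functions $\xi=G(x)(\eta-x)$ are coordinates of $X$ over $\widehat A_{s,\C}$ that vanish at $x$ and satisfy $d\xi=\omega$ at $x$. As $x$ and $\omega$ are real, the conjugate coordinates $\overline\xi$ have the same properties. Hence $\overline\xi=\xi+P(\xi)$, where $P$ has only terms of degree at least~$2$.

Choose $e$ so large that $s^{-e}P(s^e\,\cdot\,)$ has coefficients in $s\widehat A_\C$. Then the ring $\Theta=\widehat A_\C[\xi/s^e]$ is stable under conjugation, and the coordinates $\xi/s^e$ are real modulo $s$. The matrix $G(\eta)G(x)^{-1}$ expresses $\omega$ in terms of $d\xi$ and is the identity at $\xi=0$. Increasing $e$, we may thus assume that this matrix and its inverse have entries in $\Theta$.

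Now take $x_1\in(A_{s,\C})^n$ close to $x$, and put $\zeta=s^{-e}G(x_1)(\eta-x_1)$. These are coordinates of $X_\C$ over $A_{s,\C}$, which differ from $\xi/s^e$ by an affine map close to the identity. Hence $\Theta=\widehat A_\C[\zeta]$. By \eqref{Eq:Glue}, the ring $A_\C[\zeta]$ is the preimage of $\Theta$ in $\OO(X)_\C$. It is therefore stable under conjugation, and defines a form $X'$ over $A$ that extends $X$. By the properties of $\Theta$, the form $X'$ is trivial over $A/(s)$, it is framed by $\omega/s^e$, and $x\in X'(\widehat A)$.

Assertion \ref{Ext1} follows from \eqref{Eq:Glue}, applied to $C$. For \ref{Ext2}, observe that $X'(\widehat C)$ is an open subset of $X(\widehat C_s)\simeq(\widehat C_s)^n$ that contains the image of $x$. It thus meets the image of $X(C_s)\simeq (C_s)^n$, and we apply \ref{Ext1}.
\end{proof}

Instead of an affine space, we can put any form that maps to $X$ above the divisor.

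\begin{lemma}\label{Lem:Tube}
Let $S$ be a smooth affine variety and $B=S\times\Spec(\R[c])$. Let $Z\subset\A^k\times S$ be a form over $S$ that is a complete intersection, $X$ be a framed form over $S\times\Gm\subset B$, and $\iota\colon Z\times\Gm\to X$ be a morphism over $S\times\Gm$. Then there exist a framed form $X'$ over $B$ and a $B$-morphism $\iota'\colon Z\times\A^1\to X'$ such that:
\begin{enumerate}
\item Above $\{c\neq0\}$, the form $X'$ is the product of $X$ with an affine space, and the first component of $\iota'$ is $\iota$.
\item Above $\{c=0\}$, the form $X'$ is the product of $Z$ with an affine space.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I=(g_1,\ldots,g_p)$ be the ideal of $Z$, where $p$ is the codimension, and let
\[Y=\{(w,y)\in\A^k\times\A^p\mid g_i(w)=cy_i \text{ for all } i\}\]
over $B$. This scheme is smooth over $B$, with ring $\OO(B)[w][I/c]$. Its fibre is $\A^k$ above $c\ne0$, and it is $Z\times\A^p$ above $c=0$. Replacing $Z\subset\A^k$ with $Z\times\{0\}\subset\A^k\times\A^l$ replaces $Y$ with $Y\times \A^l$.

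We claim that for large $l$, this makes $Y$ a framed form over $B$. The module $\Omega_{Y/B}$ is stably free, so it becomes free. Let $\alpha\colon\A^n\to\A^k$ be a parametrisation of $Z_\C$ over $S_\C$, and extend its inverse to $\beta\colon\A^k\to\A^n$. The automorphism $(w,w')\mapsto(w,w'+\beta(w))$, followed by $(w,w')\mapsto(w-\alpha(w'),w')$, sends $Z_\C\times\{0\}$ onto $\{0\}\times\A^n$. For this linear centre, the modification is an affine space over $B_\C$. This proves the claim.

Since $Z$ is smooth over $S$, the formal completion of $\A^k\times S$ along $Z$ retracts onto $Z$. As $I\subset c\,\OO(Y)$, this gives a point $\rho$ of $Z$ with values in the $c$-adic completion of $\OO(Y)$. Its restriction to $Z\times\A^1=\{y=0\}\subset Y$ is the projection onto $Z$. We apply Lemma~\ref{Lem:Ext} to the pullback of $X$ to $Y\setminus\{c=0\}$ and to the point $\iota(\rho,c)$. This gives a framed form $X'$ over $Y$, hence over $B$, with the required fibres. The morphism $\iota'$ exists by Lemma~\ref{Lem:Ext}\ref{Ext1}, applied to $C=\OO(Z\times\A^1)$.
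\end{proof}

\section{Moore spaces}\label{Sec:Moore}

Throughout this section, $\Lambda$ is a Laurent polynomial ring over $\R$ or $\C$, possibly in no variables.

\subsection{Words in a generic matrix}

\begin{definition}
Let $Z$ be the generic $2\times2$ matrix. For $t\in\Lambda^\times$, let $Z_t$ be the conjugate of $Z$ by $\mathrm{diag}(t,1)$, and denote by $Z_t^{-1}$ its adjugate. A \emph{word} of length $l\ge1$ is a product $E=Z_{t_1}^{\epsilon_1}\cdots Z_{t_l}^{\epsilon_l}$ with $\epsilon_i=\pm1$. Its \emph{class} is the element
\[[E]=\sum_i\epsilon_i\cl{t_i}\]
of the group ring $\Z[\Lambda^\times/(\Lambda^\times)^2]$.
\end{definition}

Every element of the group ring is the class of a word. Substituting a word $F$ for $Z$ in a word $E$ gives a word $E\circ F$, and $[E\circ F]=[E][F]$.

\begin{lemma}\label{Lem:Words}
If $[E]=[F]$, then there exists $g\in\SL_2(\Lambda[Z])$ such that $E\equiv gF$ modulo $\det Z-1$.
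\end{lemma}

\begin{proof}
Let $\widetilde R=\Lambda[Z]$ and $R=\widetilde R/(\det Z-1)$. Let $H$ be the normal subgroup of $\SL_2(R)$ consisting of the matrices all of whose conjugates lift to $\SL_2(\widetilde R)$. It suffices to show that the image of a word in $\SL_2(R)/H$ depends only on its class.

For a column $p=(p_1,p_2)^T$ and a scalar $\mu$, the matrix
\[T(\mu,p)=1+\mu\, p\,(-p_2,p_1)\]
has determinant one, over any ring. Moreover, $yT(\mu,p)y^{-1}=T(\mu,yp)$ for $y\in\SL_2$. Lifting $\mu$ and $yp$ arbitrarily, we see that $H$ contains all elementary matrices. It thus contains $\mathrm{diag}(u,u^{-1})$ for $u\in\Lambda^\times$, so that $Z_{tu^2}\equiv Z_t$ modulo $H$. It remains to show that $Z_t$ and $Z_{t'}$ commute modulo $H$.

Let $a$ be the upper left entry of $Z$, which is also that of $Z_t$ and $Z_{t'}$. Over $R_a$, the matrix $Z_t$ is a product of elementary matrices, say
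\[Z_t=\prod_{i=1}^lT(\mu_i,p_i),\qquad \mu_i\in a^{-j}R,\quad p_i\in R^2.\]
Put $e=2lj$. Modulo $a^e$, the off-diagonal entries of $Z_{t'}$ are units, so $Z_{t'}$ is a product of elementary matrices over $R/(a^e)$. Hence $Z_{t'}$ is congruent modulo $H$ to a matrix $w\equiv1\pmod{a^e}$. For each $y\in\SL_2(R)$, we have
\[y\,Z_twZ_t^{-1}w^{-1}y^{-1}=\prod_iT(\mu_i,yp_i)\cdot\Big(\prod_iT(\mu_i,ywp_i)\Big)^{-1}.\]
Lift $\mu_i$ to $a^{-j}\widetilde R$, and lift $yp_i$ and $ywp_i$ to columns over $\widetilde R$ that are congruent modulo $a^e$. The two products then lift to matrices $U,U'\in\SL_2(\widetilde R_a)$ with entries in $a^{-lj}\widetilde R$, such that $U-U'$ has entries in $a^{e-lj}\widetilde R$. Thus $UU'^{-1}=1+(U-U')U'^{-1}$ belongs to $\SL_2(\widetilde R)$. The commutator of $Z_t$ and $w$ therefore lies in $H$.
\end{proof}

\subsection{The varieties $M(E)$}

\begin{notation}
Fix $m\ge2$. We write the points of $\A^{2m}$ as $z=(z^+,z^-)$ with $z^\pm\in\A^m$, and put
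\[q(z)=\sum_{i=1}^m z_i^+z_i^-,\qquad Z(z)=\begin{pmatrix}z_1^+&-z_2^-\\ z_2^+&\phantom{-}z_1^-\end{pmatrix},\qquad\delta=\det Z(z).\]
For a word $E$ of length $l$, let $\pi_E=1+\delta+\cdots+\delta^{l-1}$. We define an endomorphism $\widehat E=(\widehat E^+,\widehat E^-)$ of $\A^{2m}_\Lambda$ by
\[Z(\widehat E(z))=E(Z(z)),\qquad \widehat E_i^+(z)=z_i^+,\quad \widehat E^-_i(z)=\pi_Ez_i^-\quad\text{for }i\ge3.\]
As $q(\widehat E(z))=\delta^l+\pi_E\cdot(q(z)-\delta)$, we have
\begin{equation}\label{Eq:q}\tag{$\spadesuit$}
q(\widehat E(z))-1=\pi_E\cdot(q(z)-1).
\end{equation}
\end{notation}

\begin{definition}
We denote by $M(E)$ the product of $\A^{m+1}$ with the $\Lambda$-scheme of all $(v,z,y,y_0)\in\A^{2m}\times\A^{2m}\times\A^m\times\A^1$ such that
\[v^+=\widehat E^+(z)+\tau y,\qquad q(z)=1+\tau y_0,\qquad\text{where }\tau=q(v)-1.\]
\end{definition}

The factor $\A^{m+1}$ is only there for framing and stabilisation, and we omit it from the formulas. Where $\tau\neq0$, the functions $(v,z)$ identify $M(E)$ with an open subset of $\A^{4m}$. Where $\tau=0$, we have $q(z)=1$, and $v^+=\widehat E^+(z)\ne0$ by \eqref{Eq:q}. The differentials of $\tau$ and of the $m+1$ equations are independent there. So $M(E)$ is a smooth complete intersection of relative dimension $5m+1$ over $\Lambda$, its module of relative differentials is free, and $\{\tau=0\}$ is a smooth divisor.

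\begin{lemma}\label{Lem:M}
Let $E$ and $F$ be words.
\begin{enumerate}
\item\label{M1} If $[E]=[F]$, then $M(E)\simeq M(F)$ over $\Lambda$.
\item\label{M2} If $[E]=1$, then $M(E)\simeq\A^{5m+1}_\Lambda$.
\item\label{M3} There is a morphism $M(E\circ F)\to M(E)$ given by
\[(v,z,y,y_0)\mapsto(v,\widehat F(z),y,\pi_Fy_0).\]
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{M1} We have $\delta-1=q(z)-1-\sum_{i\ge3}z_i^-z_i^+$. The matrix of Lemma~\ref{Lem:Words} can thus be completed to a block triangular matrix $g\in\SL_m(\Lambda[z])$ with $\widehat E^+\equiv g\widehat F^+$ modulo $q(z)-1$. The automorphism $(v^+,v^-,z)\mapsto(gv^+,(g^T)^{-1}v^-,z)$ preserves $\tau$ and pulls the ideal $I_E=(\tau,\,q(z)-1,\,v^+-\widehat E^+)$ back to $I_F$. As the ring of $M(E)$ is $\Lambda[v,z][I_E/\tau]$, this gives the isomorphism.

\ref{M2} By \ref{M1}, we may assume that $E=Z$. We eliminate $z^+=v^+-\tau y$, and replace $y_0$ with $y_0'=y_0+\sum_i y_iz_i^-$. The remaining equation is
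\[\textstyle\sum_i v_i^+z_i^--\tau y_0'=1.\]
It is linear in $(z^-,y_0')$ over $\Lambda[v,y]$, and has the solution $(v^-,1)$. So it defines the total space of the kernel of a unimodular row over $\A^{3m}_\Lambda$, whose product with $\A^1$ is an affine space.

\ref{M3} This follows from \eqref{Eq:q} and from $(\widehat{E\circ F})^+=\widehat E^+\circ\widehat F$.
\end{proof}

\subsection{Real loci}
Suppose now that $\Lambda$ is defined over $\R$. Each real point $b$ of $\Spec(\Lambda)$ gives a ring homomorphism $\sgn_b$ from the group ring to $\Z$, which sends $\cl t$ to the sign of $t(b)$.

\begin{lemma}\label{Lem:RealM}
Let $E$ and $F$ be words.
\begin{enumerate}
\item\label{RM1} If $\sgn_b[E]=d\ge1$, then the real locus of the fibre of $M(E)$ above $b$ is homotopy equivalent to $P^m(d)$.
\item\label{RM2} Let $T$ be a manifold with a smooth map to the set of real points $b$ where $\sgn_b[F]=1$. Then $M(E\circ F)\to M(E)$ induces a homotopy equivalence between the pullbacks to $T$ of the real loci.
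\end{enumerate}
\end{lemma}

\begin{proof}
We cut the real locus $L$ of the fibre along $\tau=0$. The piece $L_-$ is contractible, because $\{q<1\}\subset\R^{2m}$ is star-shaped. The maps $v^+\colon L_+\to\R^m\setminus\{0\}$ and $z^+\colon L_0\to\R^m\setminus\{0\}$ are homotopy equivalences. Under these, the map $L_0\to L_+$ corresponds to $\widehat E^+\colon\{q=1\}\to\R^m\setminus\{0\}$.

To compute its degree, we restrict it to the unit sphere $\{z^+=z^-\}$ of $\{q=1\}$. There, $Z(z)=\rho R_\vartheta$, where $\rho\ge0$ and $R_\vartheta$ is a rotation, and
\[\widehat E^+(z)=\big(\rho^lE(R_\vartheta)e_1,\;z_3^+,\ldots,z_m^+\big).\]
The degree is thus that of the loop $\vartheta\mapsto E(R_\vartheta)$ in $\SL_2(\R)$. Degrees of loops add under products, and conjugation by $\mathrm{diag}(t,1)$ multiplies them by the sign of $t$. So the degree is $\sgn_b[E]$, and \ref{RM1} follows from Lemma~\ref{Lem:Cut}.

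The map in \ref{RM2} preserves $v$, so it is a homotopy equivalence on the two pieces where $\tau\ne0$. On the third piece, it has degree $\sgn_b[F]=1$ on each fibre of $T\times\{q=1\}\to T$. We conclude again with Lemma~\ref{Lem:Cut}.
\end{proof}

We write $h=1-\cl{-1}$. This element vanishes over $\C$ and satisfies $\sgn_b h=2$. So, if $[E]=1+\kappa h$ with $\kappa\ge0$, then $M(E)$ is a framed form over $\R$ whose real locus is homotopy equivalent to $P^m(1+2\kappa)$.

\begin{lemma}\label{Lem:Wedge}
For each odd $d$, a finite wedge of copies of $P^m(d)$ is realised by a form of dimension $5m+2$.
\end{lemma}

\begin{proof}
Let $M$ be the above form for $d=1+2\kappa$. Apply Lemma~\ref{Lem:Ext} to $A=\R[x]$, to $s=(x-1)\cdots(x-k+1)$, to the constant form $M$ and to a constant section. In the real locus of the result, $k$ copies of $M(\R)\times\R$ are joined in a chain along contractible hypersurfaces. By Lemma~\ref{Lem:Cut}, this is a wedge of $k$ copies of $M(\R)$ up to homotopy.
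\end{proof}

The next lemma will allow us to approximate continuous maps to $M(E)(\R)$ by algebraic ones.

\begin{lemma}\label{Lem:Omega}
Let $\Lambda=\R$. There exist a polynomial $\Pi$ on $\A^{3m+1}$, a morphism $\Psi\colon\{\Pi\ne0\}\to M(E)$, and a Euclidean open subset $U\subset\R^{3m+1}$ on which $\Pi$ does not vanish, such that $\Psi\colon U\to M(E)(\R)$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
For $(\lambda,w,x)\in\A^1\times\A^m\times\A^{2m}$, put
\[\rho=\lambda^2+\textstyle\sum_i w_i^2,\qquad z=(w,w/\rho),\qquad v=\widehat E(z)+\lambda x.\]
We have $q(z)-1=-\lambda^2/\rho$. So, by \eqref{Eq:q}, $q(v)-1=\lambda\theta$, where $\theta$ is a polynomial in $\lambda,w,x,1/\rho$. We define
\[\Psi(\lambda,w,x)=\big(v,\;z,\;x^+/\theta,\;-\lambda/(\rho\theta)\big)\]
where $\rho$ and $\theta$ are invertible, and put $U=\{\rho>0,\ \theta>0\}$. Then $\tau\circ\Psi=\theta\lambda$, so it suffices to check the hypothesis of Lemma~\ref{Lem:Cut}(2).

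Where $\lambda\ne0$, we can use $(\lambda,w,v)$ as coordinates, and $U$ is given by $\lambda(q(v)-1)>0$. So $\Psi$ is a homotopy equivalence on these two pieces. Where $\lambda=0$, the set $U$ is given by $w\neq0$ and $dq_{\widehat E(z)}(x)>0$. It is a bundle of half-spaces over $\R^m\setminus\{0\}$, with projection $w=z^+\circ\Psi$. So $\Psi$ is a homotopy equivalence on this piece too.
\end{proof}

\subsection{A family that depends on signs}

\begin{proposition}\label{Prop:Switch}
Let $m\ge2$, $r\ge1$, and let $d\ge 1$ satisfy $d\equiv1\pmod{2^{r+2}}$. Put $B=\Spec(\R[t_1^{\pm1},\ldots,t_r^{\pm1},c])$. There exist a form $M=M(E_0)$ over $\R$ with $M(\R)\simeq P^m(d)$, a framed form $\GG$ over $B$, and a $B$-morphism $\iota\colon M\times B\to\GG$, with the following properties:
\begin{enumerate}
\item\label{S1} For each manifold $T$ with a smooth map to the subset of $B(\R)$ where $t_1,\ldots,t_r,c>0$, the morphism $\iota$ induces a homotopy equivalence from $M(\R)\times T$ to the pullback of $\GG(\R)$ to $T$.
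\item\label{S2} Above each real point where some $t_i$ is negative, the real locus of the fibre of $\GG$ is contractible.
\item\label{S3} The form $\GG$ is trivial over every $\OO(B)$-algebra in which $-c$ is the square of a unit.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $d=1+2^{r+2}\kappa$ and $p=\prod_i(1+\cl{t_i})$, so that $p^2=2^rp$. We choose words with classes
\[\begin{array}{ll}
{[E_0]}=1+2^{r+1}\kappa h,&\\
{[E_1]}=1+2\kappa hp,& {[F_1]}=1+2\kappa h(2^r-p),\\
{[E_2]}=1+\kappa hp(1+\cl c),\qquad& {[F_2]}=1+\kappa hp(1-\cl c),
\end{array}\]
where $E_0$ is defined over $\R$, the words $E_1,F_1$ over $S=\Gm^r$, and $E_2,F_2$ over $S\times\Gm$. All these classes are equal to $1$ over $\C$, so the $M(E_i)$ are framed forms by Lemma~\ref{Lem:M}\ref{M2}. We have $[E_1][F_1]=[E_0]$ and $[E_2][F_2]=[E_1]$. Lemma~\ref{Lem:M} thus gives morphisms
\[M(E_0)\times S\to M(E_1),\qquad M(E_1)\times\Gm\to M(E_2).\]
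Applying Lemma~\ref{Lem:Tube} to the second one, we get $\GG$ and a morphism $M(E_1)\times\A^1\to\GG$. We define $\iota$ by composing it with the first one.

We have $\sgn[E_0]=d$. If $c$ and all $t_i$ are positive at $b$, then $\sgn_b[F_1]=\sgn_b[F_2]=1$. If some $t_i$ is negative, then $\sgn_b[E_1]=1$, and $\sgn_b[E_2]=1$ if $c\neq 0$. So \ref{S1} and \ref{S2} follow from Lemma~\ref{Lem:RealM}. Finally, $h(1+\cl{-1})=0$, so $[E_2]$ becomes $1$ after the substitution $c=-\lambda^2$, where $\lambda$ is a new invertible variable. This gives \ref{S3}.
\end{proof}

\section{Realisation of mod 2 acyclic complexes}\label{Sec:Real}

\subsection{Approximation up to the boundary}
We shall need to cut a real locus along a noncompact algebraic hypersurface of prescribed topology. Polynomials do not give enough control at infinity for this, so we adjoin square roots. It will be important that their number depends only on the dimension. We say that an element of $\OO(N)$ is \emph{positive} if it is positive on $N(\R)$.

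\begin{lemma}\label{Lem:Corners}
Let $N$ be a form over $\R$ of dimension $n$. There exist positive elements $q_1,\ldots,q_n\in\OO(N)$ and a compact manifold with corners $W$ with interior $N(\R)$, such that every smooth function on $W$ is a $C^1$-limit of smooth functions on $W$ of the form
\[f/g,\qquad f\in\OO(N)[\sqrt{q_1},\ldots,\sqrt{q_n}],\quad g\in\OO(N)\text{ positive}.\]
\end{lemma}

\begin{proof}
Take a smooth projective real completion of $N$ whose boundary has simple normal crossings. We blow up all strata of the boundary in order of increasing dimension, and group the boundary components according to the dimension of the stratum they come from. This gives a completion $\overline N$ whose boundary is the union of $n$ smooth transversal divisors $\Delta_1,\ldots,\Delta_n$, possibly disconnected or empty.

For each $i$, choose finitely many sections $\gamma_i=(\gamma_{ij})_j$ of $\OO(\Delta_i)$, defined on a Zariski neighbourhood of $\overline N(\R)$, that generate it at every real point. They exist because twice a very ample divisor has a section without real zeros. On $N$, they are rational functions regular at all real points, so $\gamma_{ij}=f_{ij}/g_i$ with $g_i$ positive. Put
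\[\textstyle q_i=\sum_jf_{ij}^2,\qquad e_i=\gamma_i/\lvert\gamma_i\rvert=(f_{ij}/\sqrt{q_i})_j.\]
Let $W$ be the closure of the graph of $(e_1,\ldots,e_n)$ in the product of $\overline N(\R)$ with $n$ spheres. Near a real point where $\Delta_i=\{x_i=0\}$, we have $\gamma_i=\gamma_i'/x_i$ with $\gamma_i'$ regular and nonzero, so $e_i=\sgn(x_i)\gamma_i'/\lvert\gamma_i'\rvert$. Above a neighbourhood of each real point, $W$ is thus a disjoint union of embedded closed orthants. Hence $W$ is a compact manifold with corners. It is embedded in a Euclidean space by the $e_i$ and by regular functions on $\overline N(\R)$, all of which have the stated form. We conclude by the Weierstrass approximation theorem.
\end{proof}

\subsection{Cutting a real locus}

\begin{lemma}\label{Lem:Thick}
Let $N=N'\times\A^3$ be a form over $\R$ of dimension $n$, and let $W_0$ be a compact manifold with interior diffeomorphic to $N(\R)$. Let $W_1$ be a compact stably parallelisable manifold of dimension $p$, homotopy equivalent to $W_0$. If $n\ge2p+4$, then $W_2=W_1\times D^{n-p}$, with rounded corners, embeds in $\Int(W_0)$ in such a way that $W_0\setminus\Int(W_2)$ is an h-cobordism.
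\end{lemma}

\begin{proof}
By general position, the homotopy equivalence is homotopic to an embedding $W_1\to\Int(W_0)$. Its normal bundle is stably trivial by Lemma~\ref{Lem:Necessary}, hence trivial as its rank exceeds $p$. This gives the embedding of $W_2$. The inclusions in $W_0$ of $\partial W_2$ and of $W_0\setminus\Int(W_2)$ are isomorphisms on $\pi_1$, because $n-p\ge3$. The same holds for $\partial W_0$, because of the factor $\R^3$. By excision, the pair $(W_0\setminus\Int(W_2),\partial W_2)$ is acyclic with all local coefficients, and by duality so is $(W_0\setminus\Int(W_2),\partial W_0)$.
\end{proof}

Given maps $f_1,\ldots,f_k\colon P\to K$, we call \emph{cone of the $f_i$} the space obtained from $K$ by attaching $k$ disjoint cones over $P$ along these maps.

\begin{lemma}\label{Lem:Wall}
Let $P,K$ be finite connected complexes. Suppose that the cone $Q$ of $f_1,\ldots,f_k\colon P\to K$ is simply connected and has dimension at most $n_0$. Let $N=N'\times\A^3$ be a form of dimension $n\ge4n_0+8$ with $N(\R)\simeq Q$, and let $W$ be as in Lemma~$\ref{Lem:Corners}$. Then there is a nonempty $C^1$-open set of smooth functions $s$ on $W$ that have $0$ as a regular value and cut $N(\R)$ into pieces $N_-,N_0,N_+$ as follows:
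\begin{enumerate}
\item The piece $N_-$ is homotopy equivalent to $K$.
\item The piece $N_0$ has $k$ components, each homotopy equivalent to $P$, and its inclusion in the compact set $\{s=0\}\subset W$ is a homotopy equivalence.
\item The piece $N_+$ has $k$ contractible components, each bounded by one component of $N_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that the $f_i$ are simplicial. Let $p=2n_0+2$. By general position, $Q$ embeds in $\R^p$ in such a way that it meets the slab $\{\lvert x_p\rvert\le1\}$ in $k$ vertical copies of $P\times[-1,1]$, with the mapping cylinder of the $f_i$ below the slab and the $k$ cones above it. Let $W_1$ be a compact smooth regular neighbourhood of $Q$ that is a product near $\{x_p=0\}$. The function $x_p$ cuts $W_1$, and hence $W_2=W_1\times D^{n-p}$, into pieces of the required homotopy types.

Choose a vector field near $\partial W$ that points strictly outwards along every face. Removing a collar made of its trajectories, we get a compact manifold $W_0\subset N(\R)$ with smooth boundary. By Lemma~\ref{Lem:Thick} and the h-cobordism theorem, $W_2$ embeds in $W_0$ with a product as complement. So there is a vector field $\xi$ on $W\setminus\Int(W_2)$ whose trajectories run from $\partial W_2$ to $\partial W$, transversally at both ends. We can choose it tangent to the levels of $x_p$ near $\partial W_2\cap\{x_p=0\}$. We extend $x_p$ from $W_2$ so that it is constant on the trajectories, and smooth it away from its zero set. This gives a smooth function $s_0$ on $W$, with $0$ as a regular value and with $\xi s_0=0$ near $\{s_0=0\}$.

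If $s$ is $C^1$-close to $s_0$, then a small perturbation of $\xi$ is tangent to $\{s=0\}$, and its trajectories still run from $\partial W_2$ to $\partial W$. The pieces cut by $s$, in $W$ as well as in $N(\R)$, thus retract by deformation onto their intersections with $W_2$. These are isotopic to the pieces cut by $x_p$, because $0$ is a regular value of $x_p$ on $W_2$ and on $\partial W_2$.
\end{proof}

\subsection{Removing cones}

\begin{proposition}\label{Prop:Remove}
Let $n_0>m\ge2$ and let $d\ge1$ satisfy $d\equiv1\pmod{2^{4n_0+11}}$. Let $K$ be a finite connected complex of dimension at most $n_0$. Suppose that the cone $Q$ of some maps $f_1,\ldots,f_k\colon P^m(d)\to K$ is simply connected and is realised by a form of dimension at most $n_0$. Then $K$ is realisable.
\end{proposition}

\begin{proof}
Put $n=4n_0+8$. Taking a product with an affine space, we realise $Q$ by a form $N=N'\times\A^3$ of dimension $n$. Let $M$, $\GG\to B$ and $\iota$ be given by Proposition~\ref{Prop:Switch} for $r=n+1$, and let $\Psi\colon U\to M(\R)$ be given by Lemma~\ref{Lem:Omega}. With $q_i$ and $W$ as in Lemma~\ref{Lem:Corners}, we put
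\[A=\OO(N)[u_1,\ldots,u_n]/(u_1^2-q_1,\ldots,u_n^2-q_n),\qquad\widetilde N=\Spec(A).\]
The morphism $\widetilde N\to N$ is finite and free, and \'etale above $N(\R)$. The real locus of $\widetilde N$ consists of $2^n$ copies of $N(\R)$. We identify $N(\R)$ with the \emph{main sheet}, on which all $u_i$ are positive.

\smallskip
{\bf (A)} We first choose the algebraic data. By Lemmas~\ref{Lem:Corners} and~\ref{Lem:Wall}, there exist $s\in A$ and a positive $g\in\OO(N)$ such that $s/g$ cuts $N(\R)$ into pieces $N_-,N_0,N_+$ as in Lemma~\ref{Lem:Wall}. Adding to $s$ a small general real multiple of $g$, we may assume that its norm in $\OO(N)$ is not zero. Then $s$ is a nonzerodivisor of $A$.

Choose a continuous map from the compact set $\{s/g=0\}\subset W$ to $U$ that is a homotopy equivalence on each component. We approximate it by means of Lemma~\ref{Lem:Corners} and compose with $\Psi$. This gives an element $a\in A$ without zeros on $N_0$, and a morphism
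\[\varphi\colon\Spec(A_a)\to M\]
that restricts to a homotopy equivalence from each component of $N_0$ to $M(\R)$.

The function $q_1\cdots q_n(a^2+s^2)$ is positive on the main sheet, so its inverse is bounded there by a polynomial \cite[Proposition~2.6.2]{BCR}. Multiplying it by a suitable positive element of $\OO(N)$, we obtain $\sigma\in A$ such that $\sigma>1$ on the main sheet. In $A_\sigma$, the $u_i$ are units and $a$ is invertible modulo $s$. Moreover, $\sigma$ does not vanish at the real points where $s\ne0$. So its norm is not zero, and it is a nonzerodivisor.

\smallskip
{\bf (B)} We now construct a form over $A$. Let $X_1$ be the pullback of $\GG$ by the morphism $\Spec(A_{\sigma s})\to B$ given by
\[(t_1,\ldots,t_r)=(s,u_1,\ldots,u_n),\qquad c=\sigma-1.\]
It is a framed form, and $\iota\circ\varphi$ gives a point $x\in X_1(A_{\sigma sa})$. As $a$ is invertible in the $s$-adic completion of $A_\sigma$, we can apply Lemma~\ref{Lem:Ext} to $x$. We get an extension of $X_1$ to a framed form $X_2$ over $A_\sigma$, which is trivial above $\{s=0\}$ and satisfies $x\in X_2(A_{\sigma a})$.

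Let $C$ be the ring obtained from the $\sigma$-adic completion of $A$ by inverting $\sigma$. It is noetherian and flat over $A_\sigma$, and $-c=1-\sigma$ is the square of a unit of $C$. By Proposition~\ref{Prop:Switch}\ref{S3}, the form $X_1$ is trivial over $C_s$. Hence $X_2(C)\neq\varnothing$ by Lemma~\ref{Lem:Ext}\ref{Ext2}. A second application of Lemma~\ref{Lem:Ext}, now with $\sigma$ in place of $s$, extends $X_2$ to a form $X_3$ over $A$ that is trivial above $\{\sigma=0\}$.

Let $X$ be the Weil restriction of $X_3$ from $\widetilde N$ to $N$. It is a form over $N$, hence a form over $\R$.

\smallskip
{\bf (C)} It remains to compute $X(\R)$. This manifold is the fibre product over $N(\R)$ of the restrictions of $X_3(\R)$ to the $2^n$ sheets. On a sheet other than the main one, all real fibres of $X_3$ are contractible. Indeed, they are affine spaces where $\sigma s=0$, and elsewhere Proposition~\ref{Prop:Switch}\ref{S2} applies, since some $u_i$ is negative. So $X(\R)$ is homotopy equivalent to the restriction $L$ of $X_3(\R)$ to the main sheet.

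We cut $L$ along $s=0$. The submersion $L\to N(\R)$ has contractible fibres above $N_-$, where $t_1<0$, and above $N_0$. Hence $L_-\simeq N_-\simeq K$, and the section $x$ gives a homotopy equivalence $N_0\to L_0$. On $N_+$, the functions $t_1,\ldots,t_r,c$ are all positive, so $\iota$ gives a homotopy equivalence $M(\R)\times N_+\to L_+$. The section $x$ is defined on a neighbourhood of $N_0$, and equals $\iota\circ\varphi$ outside $N_0$. The map $L_0\to L_+$ therefore corresponds to the map
\[N_0\to M(\R)\times N_+\]
whose first component is $\varphi$ and whose second component pushes $N_0$ into $N_+$. This is a homotopy equivalence, by the choice of $\varphi$ and by Lemma~\ref{Lem:Wall}(3). By Lemma~\ref{Lem:Cut}, we obtain $L\simeq L_-\simeq K$.
\end{proof}

The congruence condition on $d$ can be removed, because the dimension in Lemma~\ref{Lem:Wedge} does not depend on $d$.

\begin{proposition}\label{Prop:Remove2}
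Let $K$ be a finite mod~$2$ acyclic complex, $m\ge2$ and $d\ge1$ be odd. If the cone $Q$ of some maps $f_1,\ldots,f_k\colon P^m(d)\to K$ is simply connected and realisable, then $K$ is realisable.
\end{proposition}

\begin{proof}
Let $N$ be a form that realises $Q$, and put $n_0=\dim K+\dim N+5m+7$. The group $\widetilde H_*(K)$ is finite of odd order. We may thus choose $\ell\ge 1$, prime to this order and to $d$, such that $d\ell\equiv1\pmod{2^{4n_0+11}}$. We compose the $f_i$ with a map $P^m(d\ell)\to P^m(d)$ that is the identity on $S^{m-1}$ and has degree $\ell$ on the top cell. The cone $Q'$ of these new maps is still simply connected, and its reduced homology is finite.

The natural map $Q'\to Q$ is an isomorphism on homology with coefficients in $\Z[1/\ell]$. The map
\[Q'\to Q'/K\simeq\bigvee_{i=1}^kP^{m+1}(d\ell)\to\bigvee_{i=1}^kP^{m+1}(\ell)\]
is an isomorphism on homology localised at each prime divisor of $\ell$. Since $\widetilde H_*(Q)$ has order prime to $\ell$, the K\"unneth formula and Whitehead's theorem give
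\[Q'\simeq Q\times\bigvee_{i=1}^kP^{m+1}(\ell).\]
By Lemma~\ref{Lem:Wedge}, this space is realised by a form of dimension $\dim N+5m+7\le n_0$. So Proposition~\ref{Prop:Remove} applies.
\end{proof}

We may now prove the results of the introduction.

\begin{proof}[Proof of Theorem~$\ref{ThmA}$]
The condition is necessary by Lemma~\ref{Lem:Necessary}. Conversely, let $K$ be mod~$2$ acyclic.

Suppose first that $K$ is simply connected. We proceed by induction on the order of $\widetilde H_*(K)$. If this group is trivial, then $K$ is contractible and is realised by $\A^1_\R$. Otherwise, let $m-1\ge2$ be the lowest degree in which it is not zero. By the Hurewicz theorem, $\pi_{m-1}(K)\simeq H_{m-1}(K)$. An element of odd prime order $p$ in this group gives a map $P^m(p)\to K$ that is injective on homology. Its cone is simply connected and mod~$2$ acyclic, and the order of its reduced homology is that of $K$ divided by $p$. So the cone is realisable by induction, and $K$ is realisable by Proposition~\ref{Prop:Remove2}.

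Suppose now that $\pi_1(K)$ is generated by elements of odd order. Finitely many of them suffice, and we denote by $d$ the product of their orders. They give maps $P^2(d)\to K$ whose cone is simply connected and mod~$2$ acyclic. This cone is realisable by the first case, and so is $K$ by Proposition~\ref{Prop:Remove2}.

Finally, if $\pi_1(K)$ is finite, then its quotient by the subgroup generated by the elements of odd order is a $2$-group. This quotient is trivial, since $H_1(K;\Z/2)=0$, and we are in the previous case.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{ThmB}$]
The implication $(1)\Rightarrow(2)$ is Lemma~\ref{Lem:Necessary}. Conversely, Theorem~\ref{ThmA} provides a form $N$ with $N(\R)\simeq W$. We multiply it by a large affine space, write $N(\R)$ as the interior of a compact manifold $W_0$, and apply Lemma~\ref{Lem:Thick} with $W_1=W$. An h-cobordism of dimension at least~$6$ is invertible \cite[\S11]{Milnor}, so it becomes a half-open collar when one of its ends is removed. Hence $N(\R)$ is diffeomorphic to $\Int(W_2)=\Int(W)\times\R^k$.
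\end{proof}

\begin{proof}[Proof of Corollary~$\ref{CorC}$]
If $K$ is a connected complex with $\pi_1(K)=G$, then $H_1(K)=H_1(G)$, and we have Hopf's exact sequence
\[\pi_2(K)\to H_2(K)\to H_2(G)\to0.\]
With Lemma~\ref{Lem:Necessary}, this shows that the condition is necessary. Conversely, let $K_0$ be a finite $2$-complex with fundamental group $G$. The image of $\pi_2(K_0)$ in $H_2(K_0)$ is a free abelian group of finite rank. We attach $3$-cells to $K_0$ along spheres that represent a basis of it. The only reduced homology groups of the resulting complex are $H_1(G)$ and $H_2(G)$. If both have odd order, then this complex is mod~$2$ acyclic, and Theorem~\ref{ThmA} applies.
\end{proof}

\begin{thebibliography}{ADWW26}

\bibitem[ADWW26]{ADWW} A.~Asok, A.~Dubouloz, M.~Wendt and T.~Wittich, \emph{On biregular cancellation: reconsidering the theorem economy}, arXiv:2612.13509.

\bibitem[Asa99]{Asa} T.~Asanuma, \emph{Non-linearizable algebraic $k^*$-actions on affine spaces}, Invent. Math. 138 (1999), 281--306.

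\bibitem[Bak91]{Bak} A.~Bak, \emph{Nonabelian $K$-theory: the nilpotent class of $K_1$ and general stability}, $K$-Theory 4 (1991), 363--397.

\bibitem[BBP21]{BBP} J.~Blanc, A.~Bot and P.-M.~Poloni, \emph{Real forms of some Gizatullin surfaces and Koras-Russell threefolds}, arXiv:2108.12389.

\bibitem[BCR98]{BCR} J.~Bochnak, M.~Coste and M.-F.~Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem[Bre72]{Bredon} G.~Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem[DGL18]{DGL} A.~K.~Dutta, N.~Gupta and A.~Lahiri, \emph{On separable $\A^2$ and $\A^3$-forms}, arXiv:1802.03777.

\bibitem[DM15]{DM} A.~Dubouloz and F.~Mangolte, \emph{Fake real planes: exotic affine algebraic models of $\R^2$}, arXiv:1507.01574.

\bibitem[Jon71]{Jones} L.~Jones, \emph{The converse to the fixed point theorem of P.~A.~Smith: I}, Ann. of Math. 94 (1971), 52--68.

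\bibitem[Kam75]{Kam} T.~Kambayashi, \emph{On the absence of nontrivial separable forms of the affine plane}, J. Algebra 35 (1975), 449--456.

\bibitem[KZ99]{KZ} S.~Kaliman and M.~Zaidenberg, \emph{Affine modifications and affine hypersurfaces with a very transitive automorphism group}, Transform. Groups 4 (1999), 53--95.

\bibitem[Maz61]{Mazur} B.~Mazur, \emph{Stable equivalence of differentiable manifolds}, Bull. Amer. Math. Soc. 67 (1961), 377--384.

\bibitem[Mil66]{Milnor} J.~Milnor, \emph{Whitehead torsion}, Bull. Amer. Math. Soc. 72 (1966), 358--426.

\bibitem[Mor12]{Morel} F.~Morel, \emph{$\A^1$-algebraic topology over a field}, Lecture Notes in Math. 2052, Springer, 2012.

\bibitem[Seg78]{Segal} G.~Segal, \emph{Classifying spaces related to foliations}, Topology 17 (1978), 367--382.

\bibitem[Sub04]{Sub} S.~Subramanian, \emph{Forms of affine space}, arXiv:math/0409469.

\end{thebibliography}

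\end{document}
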